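\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbf E}}
\def\Mn{{\mathfrak M}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\eps{\varepsilon}
\def\ord{\operatorname{ord}}
\def\Exp{\operatorname{Exp}}
\def\ex{\operatorname{ex}}
\def\dist{\operatorname{dist}}

\begin{document}
\title{The second main theorem for surfaces over one-dimensional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 32H30. Secondary: 30D35, 32A38}

\begin{abstract}
Let $f$ be a Zariski dense entire curve in a smooth projective
surface $X$. Suppose that $X$ maps onto an elliptic curve, or that
some non-constant rational function on $X$ has no zeros and no
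poles along $f$. We prove for $f$ the second main theorem
conjectured by Griffiths and Vojta, with truncation at level one,
for every divisor with simple normal crossings. It follows that the
conjecture holds on all irregular surfaces. We also obtain a
quantitative division theorem for the algebra generated by
$e^{\pm h}$ and an arbitrary entire function.
\end{abstract}
\maketitle

\section{Introduction}

How few zeros can a polynomial in two algebraically independent
entire or meromorphic functions have? We answer this question when
the field generated by the two functions contains a non-constant
entire function without zeros.

Questions of this kind underlie the division theorems for algebras
of entire functions. Ritt \cite{Ri} showed that an entire quotient
of exponential sums is an exponential sum. Shields \cite{Sh} allowed
the quotient to have a few poles, and Berenstein and Dostal
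\cite{BD} treated several variables. Coman and Poletsky \cite{CP}
proved a division theorem for the algebra generated over the
rational functions by one entire function of finite order. Their
main step is to determine the polynomials in that function which
have few zeros, and the algebras containing an exponential turn out
to be exceptional.

With two generators one expects the following inequality,
conjectured by Griffiths \cite{Gr} and, in this truncated form, by
Vojta \cite{Vo}. Let $X$ be a smooth projective surface, $D$ a
reduced divisor with simple normal crossings, $A$ an ample divisor,
and $f:\C\to X$ a holomorphic map with Zariski dense image. Then for
every $\eps>0$, outside a small set of radii,
\begin{equation}\label{e:vojta}
T_f(r,K_X+D)\le\overline N_f(r,D)+\eps T_f(r,A).
\end{equation}
Here $\overline N_f$ counts the points of $f^{-1}(D)$ without
multiplicities.

For abelian surfaces (\ref{e:vojta}) is due to Yamanoi \cite{Y3}.
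Noguchi, Winkelmann and Yamanoi \cite{NWY2} proved a truncated
second main theorem for semi-abelian varieties, which applies when
there are \emph{two} independent exponentials; see also \cite{GW}.
For a surface with a fibration $\pi$ over a curve, Yamanoi's second
main theorem for small functions \cite{Y1} gives (\ref{e:vojta})
with an additional error $O_\eps(T(r,\pi\circ f))$. That settles the
conjecture when $\pi\circ f$ is small compared with $f$. Otherwise
the error is as large as the main term. For periodic targets there
is the difference analogue of Halburd and Korhonen \cite{HK}. For
pairs of plane curves, inequalities with larger constants are proved
in \cite{HWX} under genericity and degree assumptions. Our main
result is the following.

\begin{Theorem}\label{T:it}
Let $X$, $D$, $A$ and $f$ be as above. Suppose that either

(i) there is a non-constant morphism from $X$ to an elliptic curve, or

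(ii) there is a non-constant rational function $\pi$ on $X$ such
that $\pi\circ f$ has no zeros and no poles.

\noindent Then
$$T_f(r,K_X+D)\le\overline N_f(r,D)+o(T_f(r,A))$$
as $r\to\infty$ outside a set of finite logarithmic measure.
\end{Theorem}

No condition is placed on the growth of $f$. The theorem is proved
in Section \ref{S:surf}, where we deduce (\ref{e:vojta}) for every
surface carrying a non-zero holomorphic $1$-form. For the other
surfaces, without (ii), the conjecture remains open. In classical
terms, Theorem \ref{T:it} is a second main theorem for moving
targets that are not small. If $a_1,\dots,a_q$ are rational
functions in general position and $g$ is meromorphic and
transcendental over $\C(e^h)$, then
\begin{equation}\label{e:targets}
(q-2)T(r,g)+\sum_{j=1}^qT(r,a_j(e^h))\le
\sum_{j=1}^q\overline N\big(r,g=a_j(e^h)\big)
+o\big(T(r,g)+T(r,e^h)\big).
\end{equation}
So the characteristics of the targets, which enter \cite{Y1} as an
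error, appear here with the favorable sign. The division theorem is
in Section \ref{S:dt}.

Theorem \ref{T:it} is derived from Theorem \ref{T:mt}, a statement
about one meromorphic function $g$. To prove it in Section
\ref{S:smt}, we look at $g$ in the coordinate $z=h(\zeta)$ from a
random lattice point and pass to a limit, as Benjamini and Schramm
\cite{BS} do for graphs. The limit is a stationary random
meromorphic function. We show in Section \ref{S:stat} that such a
function can violate the inequality only if it is periodic. This is
reminiscent of Szeg\H o's theorem \cite{Sz} on power series with
finitely many distinct coefficients. The periodic functions are then
added to the targets.

What escapes in the limit is controlled by a Schwarz lemma for
moving punctures, proved in Section \ref{S:pr}. The use of
hyperbolic metrics here goes back to F.~Nevanlinna and Ahlfors, and
their curvature in families was computed by Wolpert \cite{Wo}.
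Holomorphic motions, and the proximity to the nearest target, were
used for small functions by Yamanoi \cite{Y2}.

\section{Preliminary results}\label{S:pr}

Throughout, $G=\C/\Lambda$ is either $\C^*$, with
$\Lambda=2\pi i\Z$, or an elliptic curve. We let $k\in\{1,2\}$ be
the rank of $\Lambda$, $B$ the smooth compactification of $G$, and
$\Exp:\C\to G$ the projection. We write $x=\operatorname{Re}z$ and
$x_\pm=\max(\pm x,0)$.

The Laplacian $\Delta$ is normalized so that $\Delta\log|z|$ is a
unit mass. Let $[a,b]\le1$ be the chordal distance. For a
meromorphic function $g$, let $A_g$ be the measure with density
$\pi^{-1}|g'|^2(1+|g|^2)^{-2}$. Then
$$\Delta\log[g_1,g_2]=Z(g_1,g_2)-A_{g_1}-A_{g_2},$$
where $Z(g_1,g_2)$ counts the solutions of $g_1=g_2$ with
multiplicities. The counting measure of a set $P$ is $n_P$. Put
$$\varphi_r(\zeta)=\log^+\frac r{\max(1,|\zeta|)},\qquad
N(r,\gamma)=\int\varphi_r\,d\gamma,\qquad T(r,g)=N(r,A_g).$$
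If $\Mn_ru$ is the mean of $u$ on $|\zeta|=r$, Jensen's formula
reads $\Mn_ru-\Mn_1u=N(r,\Delta u)$. Hyperbolic metrics have
curvature $-1$. For such a metric $\rho|d\zeta|$, we also write
$\rho^2$ for its area measure divided by $2\pi$.

A \emph{target} is a pair $(\Gamma,\Sigma)$ with the following
properties. The set $\Sigma\subset G$ is finite and non-empty. The
reduced curve $\Gamma\subset B\times\PP^1$ has no vertical
components, contains the constant sections $0,1,\infty$, and is an
unramified covering over $G\setminus\Sigma$. We denote its fibers by
$\Gamma_t$ and its local branches by $a_1,\dots,a_q$. Let $\Pi(t,y)$
be the hyperbolic density of $\PP^1\setminus\Gamma_t$, and $\varrho$
that of $\C\setminus\Exp^{-1}(\Sigma)$.

Let $h$ be a non-constant entire function, $t=\Exp h$, and let $g$
be a meromorphic function such that $(t,g)$ does not map into
$\Gamma$. Put
$$S=t^{-1}(\Sigma),\qquad \delta=\min_i\,[g,a_i(t)].$$
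Let $\kappa(p)$ be the order of vanishing of $\delta$ at $p$. It is
rational, and it is an integer if $p\notin S$. Define
$$\nu(p)=\kappa(p)\ \text{ if }p\in S,\qquad
\nu(p)=(\kappa(p)-1)^+\ \text{ if }p\notin S.$$
We regard $\kappa$ and $\nu$ as discrete measures. Enlarging the
target decreases $\delta$ and increases $\nu$.

Call a closed discrete set $P\subset\C$ \emph{admissible} if it
contains $S$, the zeros of $\delta$ and the zeros of $h'$. Let
$\rho$ be the hyperbolic density of $\C\setminus P$, and
$\rho_0=\varrho(h)|h'|\le\rho$. On $\C\setminus P$ we set
\begin{gather*}
w=\log\big(\Pi(t,g)(1+|g|^2)\big),\qquad v=w-\log(\rho/\rho_0),\\
\mu=\Delta\log\Pi(t,g),\qquad \xi=\mu-\rho^2+\rho_0^2 .
\end{gather*}

\begin{Lemma}\label{L:schwarz}
(i) With an absolute constant $C$,
$$\log\frac1\delta-\log\Big(1+\log\frac1\delta\Big)-C\le w\le
\log\frac1\delta+C.$$
If $\delta\to0$ while $t$ stays in a compact subset of
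$G\setminus\Sigma$, then
$w=\log\frac1\delta-\log\log\frac1\delta+o(1)$.

(ii) For every $\eta>0$ there is a constant $C_\eta$ such that
$$|\mu|\le(1+\eta)\rho^2+(C_\eta-1)\rho_0^2.$$
In particular, $\xi\le\eta\rho^2+C_\eta\rho_0^2$.
\end{Lemma}

\begin{proof}
(i) The upper bound is the Schwarz lemma for the spherical disk of
radius $\delta$ about $g$. Let $a\in\Gamma_t$ be the point nearest
to $g$. Two of the points $0,1,\infty$ are at a definite distance
from $a$. Comparing with the sphere punctured at $a$ and at these
two points gives the lower bound. Comparing with this surface and
with a punctured disk about $a$ gives the last assertion.

(ii) Fix $p\in\C\setminus P$ and a universal covering
$\D\to\C\setminus P$ sending $0$ to $p$. Lifting $t$ to the
universal covering of $G\setminus\Sigma$, we get a map
$\tau:\D\to\D$ with $\tau(0)=0$ and $|\tau'(0)|=\rho_0(p)/\rho(p)$.
It is locally injective, because $P$ contains the zeros of $h'$.

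Over the $\tau$-disk the points of $\Gamma_t$ move holomorphically.
By Slodkowski's theorem \cite{Sl} this motion extends to a
holomorphic motion $\phi_\tau$ of the sphere. Let
$c:\D\to\PP^1\setminus\Gamma_{t(p)}$ be a universal covering with
$c(0)=g(p)$. Let $m_\tau$ be the Beltrami coefficient of
$\phi_\tau\circ c$, extended by zero outside $\D$. It is holomorphic
in $\tau$, and $\|m_\tau\|_\infty\le|\tau|$. Let $F^m(z)=z+O(1/z)$
solve the Beltrami equation with coefficient $m$. As in \cite{Be},
the map $\phi_\tau\circ c\circ(F^{m_\tau})^{-1}$ is holomorphic in
both variables, and it is a universal covering of the fiber by
$\Omega_\tau=F^{m_\tau}(\D)$. Since $F^m$ is univalent outside $\D$,
we have $\Omega_\tau\subset\{|y|\le2\}$. The Schwarz lemma in $\tau$
then gives $\Omega_\tau\subset\{|y|\le1+3|\tau|\}$.

The function $g$ lifts to a holomorphic function
$y(\zeta)\in\Omega_{\tau(\zeta)}$ with $y(0)=0$, so $|y'(0)|\le2$.
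Let $L(m,y)$ be the logarithm of the hyperbolic density of
$F^m(\D)$. Then $\log\Pi(t,g)$ differs from
$L(m_{\tau(\zeta)},y(\zeta))$ by a harmonic function.

The function $L$ is real analytic near $(0,0)$ in
$L^\infty(\D)\times\C$. Indeed, let $F^{m,m'}$ be the quasiconformal
map fixing $\pm1,i$ with coefficient $m$ inside $\D$ and $m'$
outside. By \cite{AB}, $F^{m,m'}\circ(F^m)^{-1}(y)$ is holomorphic
in $(m,m',y)$, and it is a Riemann map of $F^m(\D)$ when $m'$ is the
reflection of $m$. Since $L(0,y)=\log(2/(1-|y|^2))$, we obtain at $p$
$$\mu/\rho^2=|y'(0)|^2+O(|\tau'(0)|)$$
with an absolute constant.

By Hurwitz's theorem, locally injective self-maps of $\D$ with
$\tau(0)=0$ and $\tau'(0)\to0$ tend to $0$ locally uniformly. Every
limit of the corresponding functions $y$ has modulus at most $1$.
Hence $|\mu|\le(1+\eta)\rho^2$ when $|\tau'(0)|$ is less than some
$\eps(\eta)>0$. In the remaining case
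$|\mu|\le C\rho^2\le C\eps(\eta)^{-2}\rho_0^2$.
\end{proof}

By the lemma, $\mu$ is locally integrable on $\C$, and near each
$p\in P$ the function $w+\kappa(p)\log|\zeta-p|$ is
$O(\log\log(1/|\zeta-p|))$. Thus, as distributions on $\C$,
$$\Delta w=\mu+2A_g-\kappa,\qquad
\Delta\log(\rho/\rho_0)=\rho^2-\rho_0^2-n_{P\setminus S}
-Z(h',0)|_{\C\setminus S}.$$
Subtracting, we get
\begin{equation}\label{e:id}
\Delta v-2A_g+\nu=\xi+\gamma,\qquad\gamma\ge0.
\end{equation}
If $P$ is the smallest admissible set, then $\gamma\le2Z(h',0)$.

We will rescale functions and measures by
$$u_R(z)=R^{-k}u(Rz),\qquad \gamma_R(U)=R^{-k}\gamma(RU),$$
so that $\Delta u_R=(\Delta u)_R$. Let $V$ be the real span of
$\Lambda$, and $\sigma$ the Lebesgue measure on $V$ for which
$V/\Lambda$ has mass $1$. Let $Q$ be a period parallelogram if
$k=2$, and $Q=\{|x|\le1,\ 0\le\operatorname{Im}z<2\pi\}$ if $k=1$.
Consider the area measure on $Q+\Lambda$, normalized so that $Q$ has
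mass $1$, and denote its rescalings by $\sigma^R$. Then
$\sigma^R\to\sigma$ as $R\to\infty$, and $\sigma^R$ gives mass at
most $Cs$ to every disk of radius $s\le1$.

\begin{Lemma}\label{L:comp}
Let $R_n\to\infty$. Let $W_n\le0$ be differences of subharmonic
functions with $\Delta W_n\ge-\gamma_n$, where the measures
$\gamma_n\ge0$ converge vaguely to a multiple of $\sigma$. Along a
subsequence one of the following holds.

(i) $W_n\to-\infty$ locally in measure, with respect to area and
also with respect to $\sigma^{R_n}$.

(ii) $W_n\to W$ in $L^1_{\rm loc}$, where $W\le0$ is locally the sum
of a subharmonic and a continuous function, and
$$\int\chi\,\Psi(W_n)\,d\sigma^{R_n}\to\int\chi\,\Psi(W)\,d\sigma$$
for all $\chi\in C_c(\C)$ and all bounded Lipschitz functions $\Psi$.
\end{Lemma}

\begin{proof}
On a disk, add to $W_n$ the logarithmic potential of the part of
$\gamma_n$ in a larger disk. We get subharmonic functions that are
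uniformly bounded above. A subsequence either tends to $-\infty$
locally uniformly, which gives (i), or converges in $L^1$. In the
second case $W_n$ is, on a smaller disk, the sum of a uniformly
convergent sequence of harmonic functions and the potentials of
weakly convergent signed measures of bounded variation. If the
kernel $\log|z|$ is replaced by $\max(\log|z|,-M)$, these potentials
converge uniformly. The replacement changes them by $O(e^{-M})$ in
$L^1(\sigma^{R_n})$, and likewise in $L^1(\sigma)$ for the limit.
Since the potential of $\sigma$ on a disk is continuous, (ii)
follows.
\end{proof}

\section{Stationary meromorphic functions}\label{S:stat}

In this section $h(z)=z$, and a target $(\Gamma,\Sigma)$ is fixed.
Let $\M$ be the space of meromorphic functions on $\C$, including
the constant $\infty$, with locally uniform spherical convergence.
We call $g\in\M$ a \emph{branch} if $(\Exp,g)$ maps into $\Gamma$.
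We write $\nu_g$ for the measure $\nu$ attached to $g$.

A random object is \emph{stationary} if its law is invariant under
translations by $\Lambda$. Let $F$ be a fundamental domain of
$\Lambda$ in $\C$; it is a horizontal strip if $k=1$. A stationary
signed measure $\gamma$ is \emph{integrable} if
$\E|\gamma|(F)<\infty$. By the ergodic theorem we then have
$\gamma_R\to\bar\gamma\sigma$ almost surely, where $\bar\gamma$ is
an invariant random variable and $\E\bar\gamma=\E\gamma(F)$.

\begin{Lemma}\label{L:prof}
Let $u\le0$ be a stationary difference of subharmonic functions.
Suppose that the negative part of $\Delta u$ is integrable. Then
$\Delta u$ is integrable. Almost surely, every sequence $R\to\infty$
has a subsequence along which
$$u_R\to-\alpha_+x_+-\alpha_-x_-\ \text{ in }L^1_{\rm loc},\qquad
\alpha_\pm\ge0,\quad\alpha_++\alpha_-=-\overline{\Delta u}.$$
If $k=2$, then $\alpha_\pm=0$.
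\end{Lemma}

\begin{proof}
Jensen's formula gives $N(R,\Delta u)\le O(1)$. So the ergodic
average of the positive part of $\Delta u$ is at most that of the
negative part, and $\Delta u$ is integrable. The density of the set
of $\lambda\in\Lambda$ with $\int_{Q+\lambda}|u|>M$ tends to $0$ as
$M\to\infty$. Hence $u_R\to0$ locally in $\sigma^R$-measure. By
Lemma \ref{L:comp}, a subsequence converges to a function $W\le0$
that vanishes $\sigma$-almost everywhere. Since
$\Delta W=\overline{\Delta u}\,\sigma$, the function $W$ is
continuous and vanishes on $V$. This proves the lemma for $k=2$. For
$k=1$, the function $W$ is non-positive and harmonic in the
half-planes $\pm x>0$, with zero boundary values. So it is linear in
each of them.
\end{proof}

Let $g$ be a stationary element of $\M$ with $A_g$ integrable. We
work on the invariant event that $g$ is not a branch. Applying Lemma
\ref{L:prof} to $\sum_i\log[g,a_i]$, we see that $\kappa$ and
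$\nu_g$ are integrable.

Suppose that $k=1$. In the half-planes $\pm x>x_0$, with $x_0$
large, each $a_i$ is single valued. There the measure $A_g+A_{a_i}$
almost surely has a finite Green potential, because its mass per
period has finite expectation. Hence $\log[g,a_i]$ is a difference
of two non-positive subharmonic functions. By the theorem of Ahlfors
and Heins \cite[Theorem 16.1.8]{Ho}, the rescalings $u_R$ of a
non-positive subharmonic function in a half-plane converge in
$L^1_{\rm loc}$ to a linear function. So
\begin{equation}\label{e:slope}
(\log[g,a_i])_R\to-\alpha_{i,\pm}|x|\quad\text{in }
L^1_{\rm loc}(\{\pm x>0\})
\end{equation}
for some $\alpha_{i,\pm}\ge0$. Put
$\alpha_\pm(g)=\max_i\alpha_{i,\pm}$. For $k=2$ put
$\alpha_\pm(g)=0$. By Lemma \ref{L:prof},
\begin{equation}\label{e:al}
\alpha_\pm(g)\le q\bar A_g+C_\Gamma .
\end{equation}
Suppose that a branch $a_i$ is meromorphic on $\C$ and periodic
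under a subgroup of finite index in $\Lambda$. The same lemma,
applied to $\log[g,a_i]$ and this subgroup, gives
\begin{equation}\label{e:al2}
\alpha_{i,\pm}\le\bar A_g+\bar A_{a_i}.
\end{equation}
We define the \emph{excess} of $g$ by
$$\ex(g)=\bar\nu_g+\alpha_+(g)+\alpha_-(g)-2\bar A_g .$$

The next lemma says that two nearby functions with the same contacts
with $\Gamma$ must meet near these contacts. A \emph{cutoff} is a
smooth function $\theta\ge0$ with compact support such that
$\Theta=\sum_{\lambda\in\Lambda}\theta(\cdot-\lambda)\le1$.

\begin{Lemma}\label{L:forced}
Let $\K\subset\M$ be a compact set containing no branch. Suppose
that $\nu_g$, and each number $\ord_p[g,a_i]$ with $p\in S$, depend
continuously on $g\in\K$. Given a cutoff $\theta$ and $\eta>0$,
there is $\eps>0$ such that
$$\int\theta\,dZ(g_1,g_2)\ge\int\theta\,d\nu_{g_1}-\eta$$
whenever $g_1,g_2\in\K$ are distinct and $\int_Q[g_1,g_2]<\eps$.
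\end{Lemma}

\begin{proof}
By compactness and the identity theorem, it suffices to consider
functions $g_n\ne\tilde g_n$ in $\K$ that both tend to $g$. We must
show that for large $n$ they meet at least $\nu_g(p)$ times near
each point $p$.

If $p\in S$, choose $i$ with $\ord_p[g,a_i]=\kappa(p)$. Orders take
values in a discrete set. So for large $n$ both $[g_n,a_i]$ and
$[\tilde g_n,a_i]$ vanish at $p$ to order $\kappa(p)$, and
$[g_n,\tilde g_n]$ vanishes at least to this order.

If $p\notin S$, suppose that $g-a_i$ has a zero of order $m\ge2$ at
$p$, in a local coordinate on the sphere. The mass of $\nu_{g_n}$
near $p$ is $m$ minus the number of distinct zeros of $g_n-a_i$
there, and it tends to $m-1$. So for large $n$ there is a single
zero, and the same holds for $\tilde g_n$. We can therefore write
$g_n-a_i=\phi_n^m$ and $\tilde g_n-a_i=\tilde\phi_n^m$, where
$\phi_n$ and $\tilde\phi_n$ tend to the same function $\phi$ with a
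simple zero at $p$. Then
$g_n-\tilde g_n=\prod_{\omega^m=1}(\phi_n-\omega\tilde\phi_n)$. By
Hurwitz's theorem each of the $m-1$ factors with $\omega\ne1$ has a
zero near $p$.
\end{proof}

\begin{Theorem}\label{T:rig}
Let $g$ be a stationary element of $\M$ with $A_g$ integrable.
Almost surely, $g$ is a branch, or $g$ is an atom of its law, or
$\ex(g)\le0$.
\end{Theorem}

\begin{proof}
We show that, apart from a null set, only countably many
non-branches have positive excess.

\emph{Step 1.} By Lusin's theorem the non-branches form, up to a
null set, an increasing union of compact sets $\K_j$ as in Lemma
\ref{L:forced}. Almost surely, the density of the set of $\lambda$
with $g(\cdot+\lambda)\notin\K_j$ tends to $0$ as $j\to\infty$. For
a cutoff $\theta$ and $M>0$ put
$$b_g(\lambda)=\min\Big(M,\int\theta\,d\nu_{g(\cdot+\lambda)}\Big).$$
The average of $b_g$ over $\Lambda$ tends to $\bar\nu_g$ as
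$M\to\infty$ and $\Theta\to1$.

By the ergodic theorem and Egorov's theorem, the non-branches of
positive excess are therefore covered, up to a null set, by
countably many sets $\mathcal C$ of the following kind. There are a
cutoff $\theta$, a set $\K=\K_j$, positive numbers $\eta,M$, and
non-negative numbers $s,b,\beta_\pm$ with
$$b+\beta_++\beta_--2s\ge4\eta,$$
such that the following hold as $R\to\infty$, uniformly for
$g\in\mathcal C$.
\begin{enumerate}
\item[(a)] $(A_g)_R$ tends to a multiple of $\sigma$ not exceeding
$s\sigma$.
\item[(b)] The rescalings of the measure with masses $b_g(\lambda)$
at the points $\lambda\in\Lambda$ tend to a multiple of $\sigma$ not
less than $b\sigma$.
\item[(c)] The rescaled counting measures of
$\{\lambda:g(\cdot+\lambda)\notin\K\}$ tend to a multiple of
$\sigma$ not exceeding $\eta\sigma/M$.
\item[(d)] If $k=1$, then (\ref{e:slope}) holds for two fixed
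indices $i_\pm$, with $\alpha_{i_\pm,\pm}\ge\beta_\pm$. If $k=2$,
then $\beta_\pm=0$.
\end{enumerate}
It suffices to prove that each $\mathcal C$ is countable.

\emph{Step 2.} Let $g_n\ne\tilde g_n$ be in $\mathcal C$, let
$R_n\to\infty$, and put $W_n=(\log[g_n,\tilde g_n])_{R_n}$. By (a),
Lemma \ref{L:comp} applies. We claim that if its second alternative
holds, then the limit $W$ vanishes on $V$.

The function $W$ is upper semicontinuous, and
$\Delta W\ge-2s\sigma$. By (d) and the triangle inequality,
$$U=W+\beta_+x_++\beta_-x_-\le0 .$$
Let $O=\{W<0\}\cap V$, which is open in $V$. By Lemma \ref{L:comp},
on compact subsets of $O$ the proportion of the points $\lambda/R_n$
with $\int_{Q+\lambda}[g_n,\tilde g_n]\ge\eps$ tends to $0$, for
every $\eps>0$. Apply Lemma \ref{L:forced} to the translates by the
remaining $\lambda$, omitting those for which one of the two
translates is not in $\K$. By (b) and (c), every limit of the
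measures $Z(g_n,\tilde g_n)_{R_n}$ is at least $(b-3\eta)\sigma$ on
$O$. Hence
$$\Delta U\ge\eta\sigma\ \text{ on }O,\qquad
\Delta U\ge-2s\sigma\ \text{ on }\C .$$

If $O=V$, then $U$ is a non-constant subharmonic function on $\C$
that is bounded above, which is impossible. If
$\emptyset\ne O\ne V$, choose a disk $D_0$ centered on $V$ with
$D_0\cap V\subset O$ and with a boundary point $p\in V\setminus O$.
Then $U(p)=0$. Let $D_\eps$ be the concentric disk whose radius is
larger by $\eps$, and let $G_\eps\ge0$ be its Green function with
pole at $p$. Since $U\le0$, the Riesz formula gives
$$0=U(p)\le-\eta\int_{D_0}G_\eps\,d\sigma
+2s\int_{D_\eps\setminus D_0}G_\eps\,d\sigma .$$
For $k=1$ the first integral is comparable to $\eps\log(1/\eps)$ and
the second is $O(\eps)$. For $k=2$ the first is comparable to $\eps$
and the second is $O(\eps^2)$. In both cases the right side is
negative for small $\eps$. So $O=\emptyset$, as claimed.

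\emph{Step 3.} If $\mathcal C$ is uncountable, it contains functions
$g_n\ne\tilde g_n$ with $[g_n,\tilde g_n]\to0$ locally uniformly.
Fix $\chi\in C_c(\C)$ with $\chi\ge0$ and $\int\chi\,d\sigma=1$, and
consider the continuous functions
$$I_n(R)=\int\chi\,\min\big(1,-(\log[g_n,\tilde g_n])_R\big)\,d\sigma^R .$$
For each large fixed $R$ we have $I_n(R)>1/2$ when $n$ is large. For
fixed $n$, Jensen's formula gives
$\Mn_R\log[g_n,\tilde g_n]\ge-CR^k$. This excludes the first
alternative of Lemma \ref{L:comp} as $R\to\infty$, so $I_n(R)\to0$
by Step 2. Hence there are $R_n\to\infty$ with $I_n(R_n)=1/2$. But
along a subsequence $I_n(R_n)$ tends to $1$ in the first alternative
of Lemma \ref{L:comp}, and to $0$ in the second, by Step 2. This
contradiction completes the proof.
\end{proof}

\section{Targets that are not small}\label{S:smt}

Let $h$ be a non-constant entire function and $t=\Exp h$. Let $g$ be
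a meromorphic function such that $(t,g)$ has Zariski dense image in
$B\times\PP^1$. Put
$$T=T(r)=T(r,g)+T(r,t),$$
where $T(r,t)$ is the characteristic with respect to a divisor of
degree one on $B$.

\begin{Theorem}\label{T:mt}
For every target $(\Gamma,\Sigma)$,
$$\Mn_r\log\frac1\delta+N(r,\nu)\le2T(r,g)+o(T)$$
as $r\to\infty$ outside a set $E$ of finite logarithmic measure.
\end{Theorem}

Put $\ell=(\log T)^{-2}$, and let $E$ be the set of $r$ with
$T(re^\ell)>2T(r)$. By Borel's lemma $E$ has finite logarithmic
measure. It does not depend on the target. From now on $r\notin E$,
and $P$ is the smallest admissible set. Since $T(r,t)\ge cr$, we
have $\log r=O(\log T)$. Let $d(t)=\min(1,\dist(t,\Sigma))$, the
distance being taken in a projective embedding of $B$. We write
$M(s,h)$ for the maximum modulus.

\begin{Lemma}\label{L:est}
For every target and for $r\le s\le re^{\ell/2}$,
\begin{gather*}
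\Mn_s\log(1/\delta)+N(s,A_g+\kappa+n_P+\rho^2)=O(T),\\
\log^+M(s,h')+N(s,Z(h',0))+\Mn_s\log(\rho/\rho_0)
+\Mn_s\log(1/d(t))=O(\log T).
\end{gather*}
\end{Lemma}

\begin{proof}
On $|\zeta|=re^\ell$ the mean of $|\operatorname{Re}h|$ if $k=1$, or
of $|h|^2$ if $k=2$, is $O(T)$. So $|h|$ and $|h'|$ are bounded by a
power of $T$ on $|\zeta|\le re^{3\ell/4}$. By Jensen's formula,
$N(s,Z(h',0))$ and $\Mn_s\log^+(1/|h'|)$ are $O(\log T)$ up to that
radius. Jensen's formula for $\sum_i\log[g,a_i(t)]$ and the first
main theorem for $t$ show that $\Mn_s\log(1/\delta)$, $N(s,\kappa)$
and $N(s,n_P)$ are $O(T)$ there.

Hence $P$ has $O(T/\ell)$ points in $|\zeta|\le re^{2\ell/3}$. Since
$\rho\le2/\dist(\zeta,P)$, it follows that
$\Mn_s\log^+\rho=O(\log T)$ for $s\le re^{\ell/2}$. Then
$$N(s,\rho^2)=N(s,n_P)+\Mn_s\log\rho+O(1)=O(T).$$
The remaining two bounds follow from
$\rho_0\ge c|h'|(1+|h|)^{-1}d(t)^{-1/2}$ and $\rho_0\le\rho$.
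\end{proof}

Next we show that $h$ has inverse branches on large disks about
almost all the points that matter. Let $Y=(\log T)^{C_0}$, where
$C_0$ is a large constant.

\begin{Lemma}\label{L:sheets}
For large $r$ there are a set $\mathcal Z$ of points of
$h^{-1}(\Lambda)$ in $|\zeta|\le re^{\ell/16}$, and a set
$\mathcal B$ with $\int_{\mathcal B}|h'|^2\le Y^6$, such that:

(i) For each $p\in\mathcal Z$ there is a holomorphic map $\psi_p$
from $\{|z|<\sqrt Y\}$ to $\{|\zeta|<re^{\ell/8}\}$ with
$\psi_p(0)=p$ and $h(\psi_p(z))=h(p)+z$. The oscillation of
$\varphi_r$ on its image is $O(Y^{-3/2})$.

(ii) If $|\zeta|\le r$, $\zeta\notin\mathcal B$, $\lambda\in\Lambda$
and $|h(\zeta)-\lambda|<\sqrt Y$, then
$\zeta=\psi_p(h(\zeta)-\lambda)$ for a unique $p\in\mathcal Z$ with
$h(p)=\lambda$.

(iii) The set $\mathcal Z\cap\mathcal B$ has $O(Y^6)$ points.
\end{Lemma}

\begin{proof}
Let $d_0(\zeta)$ be the distance from $\zeta$ to the set consisting
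of $0$ and the zeros of $h'$ in $|\zeta|\le re^{\ell/4}$. By Lemma
\ref{L:est} and the Poisson--Jensen formula, this set has at most
$Y$ points, and
$$|h''/h'|\le Y/d_0\quad\text{on }|\zeta|\le re^{\ell/8}.$$
Suppose that $|\zeta|\le re^{\ell/16}$ and
$|h'(\zeta)|d_0(\zeta)\ge Y^2$. On the disk of radius
$d_0(\zeta)/(10Y)$ about $\zeta$, the function $\log h'$ differs
from its central value by at most $1/8$. So $h$ is univalent there
and covers the disk of radius $Y/20$ about $h(\zeta)$. The preimage
of the disk of radius $\sqrt Y$ lies within distance
$2d_0(\zeta)Y^{-3/2}\le2|\zeta|Y^{-3/2}$ of $\zeta$. On it
$|h'|d_0$ differs from its central value by a factor less than $2$.

Let $\mathcal Z$ consist of the points of $h^{-1}(\Lambda)$ with
$|\zeta|\le re^{\ell/16}$ and $|h'|d_0\ge Y^2$. Let $\mathcal B$ be
the part of $|\zeta|\le re^{\ell/8}$ where $|h'|d_0\le4Y^2$. Then
(i) and (ii) hold. The integral of $|h'|^2$ over the larger set
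where $|h'|d_0\le8Y^2$ is at most
$$\int_{|\zeta|\le re^{\ell/8}}
\min\big(64Y^4d_0^{-2},\,M(re^{\ell/8},h')^2\big)\le Y^6 .$$
For $p\in\mathcal Z\cap\mathcal B$, the images under $\psi_p$ of a
small fixed disk are disjoint and lie in this larger set. This gives
(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mt}]
Put $\mathcal F(r)=\Mn_r\log(1/\delta)+N(r,\nu)-2T(r,g)$, and fix
$\eps>0$. Given a sequence $r=r_n\to\infty$ outside $E$, we find a
subsequence along which $\mathcal F\le C\eps T$, where $C$ depends
only on $(\Gamma,\Sigma)$. This proves the theorem.

\emph{Step 1. The random limit.} Let
$\Phi=\sum_{p\in\mathcal Z}\varphi_r(p)$. By the first main theorem,
$\Phi\le T+O(1)$ and $\#\mathcal Z=O(T/\ell)$. Until the end of Step
4 we assume that $\Phi\ge cT$ along the sequence, for some $c>0$.

Choose $p\in\mathcal Z$ with probability $\varphi_r(p)/\Phi$. Use
$\psi_p$ to pull back the function $g$ and the measures $A_g$,
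$\nu$, $n_P$ to the disk $|z|<\sqrt Y$. We get a random function
$g_n$ and random measures $A_n$, $\nu_n$, $n_{P_n}$. Note that
$t\circ\psi_p=\Exp$.

Let $\gamma$ be any of the measures in the first line of Lemma
\ref{L:est}, or $\nu$, and let $\gamma_n$ be its pull-back. The mass
of $\gamma$ in $|\zeta|\le re^{\ell/8}$ is $O(T/\ell)$. By Lemma
\ref{L:sheets}(i), for every bounded subset $F'$ of $F$,
$$\E\gamma_n(F')\le N(r,\gamma)/\Phi+o(1)=O(1),$$
with a bound independent of $F'$. The same holds for translates of
$F'$. So the measures are tight. The functions $g_n$ omit
$0,1,\infty$ outside $P_n$. By Montel's theorem they are tight for
local convergence in measure.

Passing to a subsequence and using Skorokhod's representation
theorem, we may assume that all these objects converge almost
surely. The sets $P_n$ then converge locally to a discrete set
$P_\infty$, and $g_n\to g_\infty$ locally uniformly outside
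$P_\infty$. By Picard's theorem $g_\infty\in\M$. Let $\nu_\infty$ be
the limit of $\nu_n$.

The limit is stationary. Indeed, fix $\lambda\in\Lambda$. By Lemma
\ref{L:sheets}, the map $p\mapsto\psi_p(\lambda)$ sends the points
of $\mathcal Z\setminus\mathcal B$ with $|p|\le r$ injectively into
$\mathcal Z$. It changes the weights by $O(Y^{-3/2}T/\ell)=o(T)$ in
total, and the points of $\mathcal Z\cap\mathcal B$ have total
weight $o(T)$. By Fatou's lemma the limit measures are integrable,
and so is $A_{g_\infty}$.

\emph{Step 2. Enlarging the target.} An atom of the law of
$g_\infty$ has a finite orbit under $\Lambda$, and finite spherical
area per period. So it is a rational function on a finite unramified
covering of $G$, and its graph projects to an algebraic curve in
$B\times\PP^1$. Choose $H\ge1$ so that
$$\E\big[(H+\bar A_{g_\infty}+\bar\nu_\infty)\,;\
\bar A_{g_\infty}>H\big]\le\eps .$$
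Then choose a finite invariant set $I$ of atoms $a$ with
$\bar A_a\le H$, such that
\begin{equation}\label{e:tail}
\E\big[(H+\bar A_{g_\infty}+\bar\nu_\infty)\,;\
g_\infty\text{ is an atom not in }I\big]\le2\eps .
\end{equation}
Add to $\Gamma$ the curves defined by the functions in $I$, and
enlarge $\Sigma$ so as to get a target $(\Gamma',\Sigma')$. The map
$(t,g)$ does not map into $\Gamma'$, since its image is Zariski
dense.

From now on $P$, $\rho$, $\rho_0$, $\varrho$, $\kappa$, $w$, $v$,
$\mu$, $\xi$, $\alpha_\pm$, $\ex$ and the word ``branch'' refer to
the new target. The measures $\nu$, $\nu_n$, $\nu_\infty$ still
refer to the old one. The corresponding measure for the new target
is $\nu'\ge\nu$. After passing to a further subsequence, we may
assume that the pull-backs of the new $n_P$, $\kappa$ and $\rho^2$
converge as in Step 1, jointly with the earlier objects.

Put $\tilde\xi=\xi-(\nu'-\nu)$. By Lemmas \ref{L:schwarz}(i) and
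\ref{L:est},
$$\Mn_r\log(1/\delta)\le\Mn_rw+O(\log T)\le\Mn_rv+O(\log T).$$
Jensen's formula and (\ref{e:id}) now give
\begin{equation}\label{e:F}
\mathcal F(r)\le N(r,\tilde\xi)+O(\log T).
\end{equation}

\emph{Step 3. Localization.} Choose $\eta>0$ so that
$\eta N(r,\rho^2)\le\eps T$ along the sequence. By Lemma
\ref{L:schwarz}(ii),
\begin{equation}\label{e:up}
\tilde\xi-\eta\rho^2\le\xi-\eta\rho^2\le C_\eta\rho_0^2 .
\end{equation}
Let $\theta$ be a cutoff, to be fixed below. Let $\chi$ be $1$ minus
the sum over $p\in\mathcal Z$ of the functions
$\theta\circ\psi_p^{-1}$. Then $0\le\chi\le1$, and by Lemma
\ref{L:sheets}(ii) we have $\chi=1-\Theta(h)$ on
$\{|\zeta|\le r\}\setminus\mathcal B$.

By the first main theorem, the part of $N(r,\rho_0^2)$ lying over a
set $U\subset G\setminus\Sigma'$ is at most the hyperbolic area of
$U$ times $T+O(1)$. Outside a set of arbitrarily small area,
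$\varrho$ is bounded, and $\int_{\mathcal B}\varphi_r|h'|^2=o(T)$.
Therefore $C_\eta\int\varphi_r\chi\,\rho_0^2\le\eps T$ for large
$r$, provided that $\Theta=1$ on the preimage of a large enough
compact subset of $G$.

Let $X_n$ be the integral of $\theta$ against the pull-back of
$\tilde\xi-\eta\rho^2$ under $\psi_p$. By (\ref{e:up}), the random
variables $X_n$ are uniformly bounded above. Replacing $\varphi_r$
by $\varphi_r(p)$ on the image of each $\psi_p$ costs
$O(Y^{-3/2}T/\ell)=o(T)$. So (\ref{e:F}) gives
\begin{equation}\label{e:loc}
\mathcal F(r)\le\Phi\,\E X_n+2\eps T+o(T).
\end{equation}

\emph{Step 4. Passing to the limit.} Let $\rho_n$ be the pull-back
of $\rho$, and $\rho_\infty$ the hyperbolic density of
$\C\setminus P_\infty$. Then $\rho_n\to\rho_\infty$ locally
uniformly outside $P_\infty$. The upper bound holds because compact
subsets of $\C\setminus P_\infty$ eventually miss $P_n$. For the
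lower bound, take a holomorphic disk in $\C\setminus P$ centered at
$\psi_p(z)$. Its image under $h$ omits $\Exp^{-1}(\Sigma')$. By the
Schwarz lemma, each smaller concentric disk therefore lies in the
image under $\psi_p$ of a fixed bounded set. Montel's and Hurwitz's
theorems then produce a limit disk in $\C\setminus P_\infty$.

We now find a stationary integrable signed measure $\xi^*$,
independent of $\theta$, such that almost surely
\begin{equation}\label{e:lim}
\limsup X_n\le\int\theta\,d\xi^* .
\end{equation}
A subscript $n$ denotes a pull-back under $\psi_p$. There are three
cases.

\emph{Case 1: $g_\infty$ is a branch.} Put
$u_n=\log(1/[g_n,g_\infty])$. Locally outside $P_\infty$, we have
$u_n\to+\infty$, and $\Delta u_n=A_{g_n}+A_{g_\infty}$ has bounded
density. By Harnack's theorem, after division by its value at a
fixed point, every subsequence of $u_n$ has a further subsequence
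tending to a positive harmonic function on $\C\setminus P_\infty$.
Such a function is constant. By Lemma \ref{L:schwarz}(i),
$w_n=u_n-c_n+o(1)$ with constants $c_n$. Hence
$\mu_n=\Delta w_n-2A_{g_n}\to0$ weakly outside $P_\infty$. We also
have $\rho_n\ge\varrho$, and (\ref{e:up}) controls a small
neighborhood of $P_\infty$. So (\ref{e:lim}) holds with $\xi^*=0$.

In the other two cases $g_\infty$ is not a branch, so by Hurwitz's
theorem $P_\infty$ is admissible for it. Let $w_\infty$, $v_\infty$,
$\xi_\infty$ be attached to $g_\infty$ and $P_\infty$, with
$h(z)=z$. The measures $\Delta w_\infty$ and
$\Delta\log(\rho_\infty/\varrho)$ are integrable by Fatou's lemma
and Lemma \ref{L:schwarz}(ii). Both functions are bounded below, so
Lemma \ref{L:prof} applies to their negatives, up to a constant.
Together with Lemma \ref{L:schwarz}(i) and (\ref{e:slope}), it gives
$$\overline{\Delta w_\infty}=\alpha_+(g_\infty)+\alpha_-(g_\infty),
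\qquad\overline{\Delta\log(\rho_\infty/\varrho)}\ge0 .$$
Therefore
\begin{equation}\label{e:v}
\overline{\Delta v_\infty}\le\alpha_+(g_\infty)+\alpha_-(g_\infty).
\end{equation}

\emph{Case 2: $g_\infty$ is neither a branch nor an atom.} The
densities of $\xi_n$ tend to that of $\xi_\infty$ outside
$P_\infty$. By (\ref{e:up}) and Fatou's lemma, (\ref{e:lim}) holds
with $\xi^*=\xi_\infty$. By (\ref{e:id}), (\ref{e:v}) and Theorem
\ref{T:rig},
$$\bar\xi^*\le\ex(g_\infty)\le0 .$$

\emph{Case 3: $g_\infty$ is an atom and not a branch.} Then
$g_\infty\notin I$. The function $h'$ has no zeros on the image of
$\psi_p$, so (\ref{e:id}) gives
$\tilde\xi_n=\Delta v_n-2A_n+\nu_n$. We have $v_n\to v_\infty$
locally uniformly outside $P_\infty$, and the measures $\Delta v_n$
have locally bounded variation. By the Riesz decomposition,
$v_n\to v_\infty$ in $L^1_{\rm loc}$. So (\ref{e:lim}) holds with
$\xi^*=\Delta v_\infty+\nu_\infty$. Apply (\ref{e:al}) to the
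branches of $\Gamma$, and (\ref{e:al2}) to the functions in $I$.
With (\ref{e:v}) this gives
$$\bar\xi^*\le C(H+\bar A_{g_\infty}+\bar\nu_\infty),$$
where $C$ depends only on $\Gamma$.

By (\ref{e:tail}), the three cases together give
$\E\bar\xi^*\le2C\eps$. Since $\xi^*$ is integrable, we can choose
the cutoff in Step 3 so that also
$\E\int\theta\,d\xi^*\le\E\bar\xi^*+\eps$. By Fatou's lemma and
(\ref{e:lim}), $\limsup\E X_n\le(2C+1)\eps$. Now (\ref{e:loc}) gives
$\mathcal F\le(2C+4)\eps T$ for large $n$.

It remains to consider a sequence along which $\Phi=o(T)$. In this
case we keep the original target. The derivation of (\ref{e:F}) and
(\ref{e:loc}) is unchanged, and the term $\Phi\,\E X_n$ is at most
$o(T)$ because $X_n$ is bounded above. So $\mathcal F\le3\eps T$ for
large $n$.
\end{proof}

\section{Entire curves in surfaces}\label{S:surf}

\begin{proof}[Proof of Theorem \ref{T:it}]
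Let $b:X'\to X$ be a birational morphism of smooth projective
surfaces, and let $D'\supset b^{-1}(D)$ have simple normal
crossings. Then
$$K_{X'}+D'-b^*(K_X+D)\ge D'-b^{-1}(D)_{\rm red}.$$
By the first main theorem, the passage from $(X,D)$ to $(X',D')$
does not decrease $T_f(r,K_X+D)-\overline N_f(r,D)$, up to a bounded
term. The characteristics with respect to ample divisors on the two
surfaces are comparable. So we may blow up $X$ and enlarge $D$.

In either case of the theorem we may therefore assume that there is
a morphism $\pi:X\to B$ with $t=\pi\circ f=\Exp h$. Choose a
rational function $y$ on $X$ that is not algebraic over $\C(B)$. We
may assume that $\phi=(\pi,y):X\to B\times\PP^1$ is a morphism, that
it is \'etale outside $D$, and that $D$ contains the fibers over
$B\setminus G$. Adding a general, sufficiently ample curve to $D$,
we may also assume that $K_X+D$ is generated by logarithmic
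$2$-forms $\omega_1,\dots,\omega_m$. Let $dz$ be the invariant form
on $G$, write $\omega_j=R_j\,dz\wedge dy$, and put
$$\mathcal R=(1+|y|^2)\Big(\sum_j|R_j|^2\Big)^{1/2},\qquad g=y\circ f.$$

Choose a target $(\Gamma,\Sigma)$ such that $\phi(D)$ lies in the
union $D_0$ of $\Gamma$ and the fibers over
$\Sigma\cup(B\setminus G)$, and such that $\phi$ is finite over
$G\setminus\Sigma$. Let $\delta$ also denote the distance from $y$
to $\Gamma_\pi$, as a function on $X$. We claim that
\begin{equation}\label{e:R}
\mathcal R\le\frac C{\delta\,d(\pi)}\quad\text{on }X\setminus\phi^{-1}(D_0).
\end{equation}

Near a point of $\Gamma$ lying over $G\setminus\Sigma$, the map
$\phi$ is branched only along a graph $y=a(t)$. So it has the form
$y-a(t)=u^e$ in local coordinates $(t,u)$, and $D\subset\{u=0\}$
there. Hence (\ref{e:R}) holds over compact subsets of
$G\setminus\Sigma$.

The function $\mathcal R\,\delta\,d(\pi)$ is semi-algebraic. If it
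is unbounded, then by the curve selection lemma it tends to infinity
along the positive real axis in a holomorphic arc
$\tau\mapsto\gamma(\tau)\in X$. This arc avoids $\phi^{-1}(D_0)$ for
small $\tau\ne0$, and $\pi(\gamma(0))\in\Sigma\cup(B\setminus G)$.
Write $\phi\circ\gamma=(t(\tau),y(\tau))$. After a rotation of the
sphere, $y(0)=0$. After replacing $\tau$ by a power of $\tau$, all
$a_i(t(\tau))$ are meromorphic, so $\delta\asymp|\tau|^n$ for an
integer $n\ge0$. For small $\tau\ne0$ and small $u$, the map
$$(\tau,u)\mapsto(t(\tau),\,y(\tau)+\tau^nu)$$
avoids $D_0$. Since $\phi$ is a finite covering outside $D_0$, this
map lifts to a map into $X\setminus D$ that equals $\gamma$ for
$u=0$. The lift is meromorphic along $\tau=0$, so the pull-backs of
the forms $\omega_j$ have at most simple poles there. Thus
$R_j\tau^n\,dz/d\tau=O(1/|\tau|)$. As
$|dz/d\tau|\asymp d(t(\tau))/|\tau|$, the function
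$\mathcal R\,\delta\,d(\pi)$ is bounded on the arc. This
contradiction proves (\ref{e:R}).

Let $m_p\in\Z$ be the order of the pole of $\mathcal R\circ f$ at
$p$, and regard $\mathfrak m=(m_p)$ as a signed measure. The measure
$\Delta\log(\mathcal R\circ f)$ equals $2A_g-\mathfrak m$ plus the
pull-back of the Fubini--Study form defined by the forms $\omega_j$.
So
$$T_f(r,K_X+D)=\Mn_r\log(\mathcal R\circ f)+N(r,\mathfrak m)
-2T(r,g)+O(1).$$
If $f(p)\notin D$, then $m_p\le0$, because $\phi$ is \'etale at
$f(p)$. If $f(p)\in D$ and $p\notin S$, then (\ref{e:R}) gives
$m_p\le\kappa(p)\le\nu(p)+1$. If $f(p)\in D$ and $p\in S$, it gives
$m_p\le\nu(p)+1+\ord_ph'$. By (\ref{e:R}) and Lemma \ref{L:est},
$$T_f(r,K_X+D)\le\overline N_f(r,D)+\Mn_r\log\frac1\delta+N(r,\nu)
-2T(r,g)+O(\log T).$$
Since $T=O(T_f(r,A))$, the result follows from Theorem \ref{T:mt}.
\end{proof}

\begin{Corollary}\label{C:irr}
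Inequality (\ref{e:vojta}) holds, outside a set of finite
logarithmic measure, on every smooth projective surface $X$ with a
non-zero holomorphic $1$-form.
\end{Corollary}

\begin{proof}
Suppose that the image of the Albanese map is a curve. Since $f$ is
Zariski dense, this curve is elliptic, and Theorem \ref{T:it}
applies.

Suppose that the image is a surface. A projective variety of
positive Kodaira dimension with a generically finite map to an
abelian variety has no Zariski dense entire curve \cite{NWY1}. So
$X$ has Kodaira dimension zero, and by the classification of
surfaces it is a blow-up of an abelian surface. For a Zariski dense
entire curve in an abelian surface, (\ref{e:vojta}) holds for every
reduced divisor, and the characteristic with respect to a point is
at most $\eps T_f(r,A)$, outside a set of finite measure
\cite{Y3,NWY2}. By the second statement the exceptional curves
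contribute at most $C\eps T_f(r,A)$ to any of the terms in
(\ref{e:vojta}). The first, applied to the image of $D$, completes
the proof.
\end{proof}

The remaining statements hold outside a set of finite logarithmic
measure.

\begin{Corollary}\label{C:plane}
Let $D_1,D_2,D_3\subset\PP^2$ be curves whose sum has simple normal
crossings and degree $n$. If $f:\C\to\PP^2$ is Zariski dense and
omits $D_1$ and $D_2$, then
$$(n-3)T_f(r)\le\overline N_f(r,D_3)+o(T_f(r)).$$
\end{Corollary}

\begin{proof}
Let $P_j$ be a homogeneous equation of $D_j$, of degree $n_j$. Apply
Theorem \ref{T:it} with $\pi=P_1^{n_2}/P_2^{n_1}$.
\end{proof}

\begin{Corollary}\label{C:targets}
Let $a_1,\dots,a_q$ be rational functions. Suppose that their graphs
in $\PP^1\times\PP^1$, together with the fibers over $0$ and
$\infty$, form a divisor with simple normal crossings. Let $h$ be a
non-constant entire function, and let $g$ be meromorphic and
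transcendental over $\C(e^h)$. Then (\ref{e:targets}) holds.
\end{Corollary}

\begin{proof}
For this divisor $D$, the class $K_X+D$ has bidegree
$(\sum_j\deg a_j,\,q-2)$. Apply Theorem \ref{T:it} to $f=(e^h,g)$.
\end{proof}

\section{A division theorem}\label{S:dt}

We return to algebras of entire functions. Let $h$ and $g$ be entire
functions of any growth, with $e^h$ and $g$ algebraically
independent. Let $Q\in\C[t,y]$ be irreducible, of degree $m$ in $t$
and $n$ in $y$. We say that $Q$ is \emph{in general position} if its
zero curve in $\PP^1\times\PP^1$, together with the lines $t=0$,
$t=\infty$ and $y=\infty$, forms a divisor with simple normal
crossings. This holds for generic $Q$ of any bidegree with
$m,n\ge1$.

\begin{Theorem}\label{T:dt}
Let $Q$ be in general position, and let $P\in\C[t^{\pm1},y]$ not be
divisible by $Q$. Then the distinct poles of
$u=P(e^h,g)/Q(e^h,g)$ satisfy
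$$\overline N(r,u=\infty)\ge m\,T(r,e^h)+(n-1)T(r,g)
-o\big(T(r,e^h)+T(r,g)\big).$$
\end{Theorem}

\begin{proof}
Let $D$ be the divisor in the definition of general position. Then
$K_X+D$ has bidegree $(m,n-1)$ on $X=\PP^1\times\PP^1$. The
restriction of $P$ to the smooth curve $Q=0$ has finitely many zeros
in $\C^*\times\C$. At a zero of order $s$, blow up $s$ times, each
time at the point of the strict transform of this curve lying over
the zero.

Let $b:X'\to X$ be the resulting map, and $D'$ the strict transform
of $D$. Each center is a smooth point of the divisor, so
$K_{X'}+D'=b^*(K_X+D)$. In local coordinates $(x_1,Q)$ at a zero of
order $s$, we have $P=x_1^sU_1+QU_2$ with $U_1$ a unit. After the
blow-ups $Q=x_1^sx_2$, so $P/Q=U_1/x_2+U_2$. Hence $P/Q$ takes the
value $\infty$ at every point of $D'$ over $\C^*\times\C$. The lift
of $(e^h,g)$ to $X'$ therefore meets $D'$ only at poles of $u$, and
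Theorem \ref{T:it} gives the result.
\end{proof}

The lower bound does not depend on $P$. In particular we obtain a
counterpart of the theorems of Ritt and Shields for an algebra with
one exponential and one arbitrary generator.

\begin{Corollary}\label{C:dt}
Let $Q$ be in general position, with $m\ge1$ and $n\ge2$, and let
$H\in\C[e^h,e^{-h},g]$. Suppose that the counting function of the
distinct poles of $H/Q(e^h,g)$ is $o(T(r,e^h)+T(r,g))$. Then
$H/Q(e^h,g)\in\C[e^h,e^{-h},g]$.
\end{Corollary}

\end{document}
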